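# Two-encoder lossy source coding is uncomputable and has no single-letter characterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm can approximate the rate–distortion region of two-encoder source coding for finite memoryless sources. This holds even when only one source is reconstructed and the source distribution is strictly positive. Moreover, for certain fixed alphabets and a fixed distortion measure, the region has no finite-letter formula with bounded auxiliary alphabets. The search for a computable characterization of the Berger–Tung problem therefore has a negative answer. The same conclusions hold for secure multiterminal source coding, for two-encoder function computation, and for the capacity of a memoryless network with two relays.

## 1. Introduction

Let $(A_i,C_i)$ be i.i.d. with law $P$ on a finite set $\mathcal A\times\mathcal C$. Alice sends Bob a function $M$ of $A^n$, Charlie sends him a function $K$ of $C^n$, and Bob outputs $\hat A^n$. Fix a distortion measure $d:\mathcal A\times\hat{\mathcal A}\to[0,1]$. Let $\mathcal R(P,d)$ be the closure of the set of triples $(R_A,R_C,D)$ for which some code uses at most $2^{nR_A}$ and $2^{nR_C}$ messages and has average expected distortion at most $D$.

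This is the one-helper problem of Berger et al. [1], a special case of the Berger–Tung problem [2]. It is also the zero-equivocation slice of the secure source coding problem of Villard and Piantanida [3], who gave inner and outer bounds that do not match in general. Characterizing these classical regions has been open since the 1970s.

### Best previous results

The two-encoder region is known in the following cases:

- one or both sources are reconstructed losslessly [4];
- the side information is uncoded [5];
- the sources are scalar Gaussian with quadratic distortion [6];
- the distortion is logarithmic loss [7].

A recent preprint treats low distortions [8]. In general, Wagner, Kelly and Altuğ [9] showed that the Berger–Tung inner bound is not tight. Shirani and Pradhan [10] enlarged the inner bound further, and Wagner and Anantharam [11] improved the outer bound. For function computation, structured codes [12] and multi-letter schemes [13] beat standard random coding.

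These results show that particular formulas fail. They leave open whether some other formula succeeds, a question discussed by Körner [14]. Negative results of that kind are known for channels with memory [15]. Exact decision problems are also known to be undecidable for networks of unbounded size and for entropy cones [16]. To my knowledge, no such result was known for a memoryless problem with a fixed number of terminals.

### New results

**Theorem 1.** There is no algorithm that, given a rational $P$, a $\{0,1\}$-valued $d$, a rational point $\mathbf r$ and a rational $\eta>0$, computes the distance from $\mathbf r$ to $\mathcal R(P,d)$ to within $\eta$. This remains true if $P$ is required to be strictly positive.

In particular, the optimal distortion at given rates cannot be approximated. There is also no computable bound on the block length needed to approach it.

Call a subset of $\mathbb R^k$ *definable* if it is described by a first-order formula over the reals using $+,\times,<,\exp$ and real constants. Entropy on a fixed alphabet is definable. Hence so is any region built from finitely many auxiliary variables of bounded cardinality using information inequalities, Markov or algebraic constraints, quantifiers, convex hulls and closures. This includes the $k$-letter version of any such region.

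**Theorem 2.** There are fixed finite alphabets and a fixed $\{0,1\}$-valued $d$ for which the set $\{(P,\mathbf r):\mathbf r\in\mathcal R(P,d)\}$ is not definable.

**Corollary 3.** Each of the following is uncomputable, and is not definable for suitable fixed alphabets:

- (a) the rate–distortion region of the Berger–Tung problem;
- (b) the rates–distortion–equivocation region of [3];
- (c) the rate region for computing a function of two separately encoded sources with vanishing block error;
- (d) the capacity, as a function of the link rates, of a memoryless channel with one sender, one receiver and two relays that have noiseless links to the receiver.

Our alphabets are large, so these results do not settle particular cases such as binary or Gaussian sources. They also do not exclude formulas with unbounded auxiliary alphabets, like those in [17].

### Method

We encode systems of permutations in a Körner–Marton problem [12] over a non-abelian group. A system obeying prescribed local rules yields a code at the Körner–Marton rates. The main work is the converse: from any code near those rates, we extract permutations of its time indices that nearly obey the rules.

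Theorem 1 then follows from the undecidability theorem behind the refutation of the Aldous–Lyons conjecture [18]. Theorem 2 uses Wilkie's theorem [19] instead.

Logarithms are binary. Rate points are compared in the sup norm, and distributions in the $\ell^1$ norm.

## 2. Rule systems

A *rule system* consists of a finite set $\Sigma$ of types, a finite set $\Gamma$ of generators, and finitely many rules. A *structure* of size $n$ consists of a type sequence $\theta\in\Sigma^n$ and a permutation $\pi_g$ of $[n]$ for each $g\in\Gamma$.

Each rule involves a nonempty word $w=g_\ell\cdots g_1$ in distinct generators. We write $wi=\pi_{g_\ell}\cdots\pi_{g_1}i$. With $E,E'\subseteq\Sigma$, there are two kinds of rule:

- the *transport rule* $(w,E,E')$ requires that $\theta_i\in E$ imply $\theta_{wi}\in E'$;
- the *loop rule* $(w,E)$ requires that $\theta_i\in E$ imply $wi=i$.

We always include the trivial rules $(g,\Sigma,\Sigma)$ for $g\in\Gamma$.

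The *frequency* of a structure is the empirical law of $\theta$. Its *defect* is the fraction of points $i$ at which some rule fails. It is *perfect* if its defect is zero. Unless indicated otherwise, constants in $O(\cdot)$ depend only on the rule system and can be computed from it.

Rule systems capture the local statistics of finite group actions. Fix a finitely generated free group $\mathcal F$, a finite set $\mathcal K\subset\mathcal F\setminus\{1\}$, and a finite set of labels. Consider an action of $\mathcal F$ on a finite labelled set. The *view* at a point $i$ records the label of $i$ and, for each $w\in\mathcal K$, the label of $wi$ and whether $wi=i$. Let $\mathrm{Stat}$ be the set of laws of the view at a uniformly random point, over all such actions.

**Lemma 4.** One can compute a rule system and a map $\nu$ from types to formal views such that:

- (a) every element of $\mathrm{Stat}$ is the image $\nu(p^*)$ of the frequency $p^*$ of a perfect structure;
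- (b) if a structure has frequency $p$ and defect $\eta$, then $\nu(p)$ is within $O(\eta)$ of $\mathrm{Stat}$.

*Proof.* Take one generator for each basis letter and one for each inverse letter. Write $\bar x$ for the letter inverse to $x$, and impose the loop rules $(\bar xx,\Sigma)$. For every occurrence of a letter $x$ in a word of $\mathcal K$, add a fresh generator $g$ and the loop rule $(\bar xg,\Sigma)$. Spell each $w\in\mathcal K$ with its fresh generators.

A type is a declared view together with a colour in $\{0,1,2\}$ for each $w\in\mathcal K$. The map $\nu$ forgets the colours. For each $w\in\mathcal K$, impose the following transport and loop rules:

- the label that $i$ declares for $wi$ is the label that $wi$ declares for itself;
- if $i$ declares $wi=i$, then $wi=i$;
- if $i$ declares $wi\ne i$, then $i$ and $wi$ have different $w$-colours.

For (a), declare the true views and properly 3-colour the nontrivial cycles of each $w$.

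For (b), let $\mathcal F$ act through the permutations of the basis letters. By the first loop rules, each spelled word agrees with this action outside $O(\eta n)$ points. Where all these words agree and no rule fails, the declared view is the true one. ∎

## 3. The source attached to a rule system

### The groups

Give each rule $\rho$ its own odd prime $m_\rho$, and put $m=2\prod_\rho m_\rho$. Choose a prime $q\equiv1\pmod m$ and elements $\zeta_\rho\in\mathbb F_q^\times$ of order $m_\rho$.

Each generator $g$ has two *ports*, $(g,\mathrm{out})$ and $(g,\mathrm{in})$. Let $V$ be the $\mathbb F_q$-space with two coordinates $(v^1,v^2)$ per port. Let $T$ be the abelian group with the following coordinates:

- for each port, a *shear* $u\in\mathbb F_q$ and a *sign* $\sigma\in\mathbb Z_2$;
- for each rule $\rho$ with word length $\ell$, *signals* $\tau_{\rho,0},\dots,\tau_{\rho,\ell}\in\mathbb Z_{m_\rho}$.

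For a type $t$, define effective signals by $\bar\tau_{\rho,0}=1_E(t)\,\tau_{\rho,0}$, by $\bar\tau_{\rho,r}=\tau_{\rho,r}$ for $0<r<\ell$, and by

$$
\bar\tau_{\rho,\ell}=\begin{cases}1_{E'}(t)\,\tau_{\rho,\ell}&\text{if }\rho=(w,E,E'),\\ \bar\tau_{\rho,0}&\text{if }\rho=(w,E).\end{cases}
$$

The *multipliers* of $a\in T$ at the ports of $g$ are

$$
\lambda_{g,\mathrm{out}}=(-1)^{\sigma_{g,\mathrm{out}}}\prod\zeta_\rho^{\bar\tau_{\rho,r-1}},\qquad
\lambda_{g,\mathrm{in}}=(-1)^{\sigma_{g,\mathrm{in}}}\prod\zeta_\rho^{\bar\tau_{\rho,r}}.
$$

Both products run over the pairs $(\rho,r)$ such that $g_r=g$ in the word of $\rho$. Each rule contributes at most one factor, so **a multiplier determines its sign and all its exponents**.

Let $a$ act on $V$, port by port, by

$$
(v^1,v^2)\longmapsto\lambda\,(v^1,\;v^2+uv^1).
$$

Choose a prime $Q>|V||T|$ and put $G_t=(V\rtimes_tT)\times\mathbb Z_Q$, where $(v,a)(v',a')=(v+av',a+a')$. All the groups $G_t$ have the same underlying set $G$.

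### The noise

Call the following coordinates *free*:

- $v^1$, $u$ and $\sigma$ at out-ports;
- $v^2$ at in-ports;
- the signals $\tau_{\rho,0}$.

The other coordinates of $V\times T$ are *dependent*. Fix a surjection $\psi$ from $\mathbb Z_Q$ onto the assignments of the free coordinates, with $\psi(0)=0$.

For $0<\varepsilon<1$, let $e\in\mathbb Z_Q$ be zero with probability $1-\varepsilon$, and otherwise uniform on the nonzero residues. Let $Z\in G$ have $\mathbb Z_Q$-coordinate $e$, free coordinates $\psi(e)$, and independent uniform dependent coordinates. Put $h=H(Z)$.

The support of $Z$ contains the identity and projects onto both direct factors of $G_t$. These factors have coprime orders, so the support generates $G_t$.

### The coding problem

Let $p$ be a law on $\Sigma$, and put $N=4|G|+1$. Take the following independent variables:

- $\Theta\sim p$, a uniform $X\in G$, and the noise $Z$;
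- a uniform bit $J$;
- two uniformly random injections $F_0,F_1:G\to[N]$, with $F=(F_0,F_1)$.

Set $Y=ZX$, computed in $G_\Theta$, and $W=F_J(Z)$. The source $P_{p,\varepsilon}$ is

$$
A=(\Theta,X,F),\qquad C=(\Theta,Y,J,W).
$$

Bob outputs a tuple $(\hat\theta,\hat\jmath,\hat z,\hat w)$. The distortion is $0$ if $\hat\theta=\Theta$ and $F_{\hat\jmath}(\hat z)=\hat w$, and $1$ otherwise. The alphabets and the distortion measure do not depend on $p$ or $\varepsilon$.

Note that $\Theta,Y,J,W,Z$ are independent, and so are $\Theta,X,J,W,Z$. The intended output is $S=(\Theta,J,Z,W)$. The *target point* is

$$
\mathbf r_{p,\varepsilon}=(h,R,0),\qquad R=H(S)=H(p)+1+h+\log N.
$$

## 4. Structures give codes

**Proposition 5.** Let $p^*$ be the frequency of a perfect structure, and suppose $p\ge(1-\kappa)p^*$ coordinatewise. Then $(\Theta^n,Z^n)$ can be recovered with vanishing block error from separate encodings of $(\Theta^n,X^n)$ and $(\Theta^n,Y^n)$, at any rates exceeding

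$$
h+\kappa\log|G|\quad\text{and}\quad H(p)+h+\kappa\log|G|.
$$

Consequently, $\mathbf r_{p,\varepsilon}$ is within $\kappa\log|G|$ of $\mathcal R(P_{p,\varepsilon},d)$.

*Proof.* Let the structure have size $L$, and match the port $(i,g,\mathrm{out})$ with $(\pi_gi,g,\mathrm{in})$. Let $B\le V^L$ consist of the vectors that agree at matched ports. Let $T_0\le T^L$ consist of the elements whose shears and signs agree at matched ports and which satisfy

$$
\tau_{\rho,r}(g_r\cdots g_1i)=\bar\tau_{\rho,0}(i)\qquad(1\le r\le\ell)
$$

for all $\rho$ and $i$. We use three facts.

1. *Each coset of $T_0$ has exactly one element with given free coordinates.* This is immediate from the definition.

2. *$T_0$ preserves $B$.* It suffices to show that multipliers agree at matched ports, which reduces to $\bar\tau_{\rho,\ell}(wi)=\bar\tau_{\rho,0}(i)$. For a transport rule, this holds because $\theta_i\in E$ implies $\theta_{wi}\in E'$. For a loop rule, it holds because $w$ fixes the points with type in $E$ and hence permutes the others.

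3. *For every $b\in T^L$, each coset of $bB$ has exactly one element with given free coordinates.* On a matched pair, $bB$ consists of the vectors equal to $(v^1,v^2)$ at the out-port and $\lambda(v^1,v^2+uv^1)$ at the in-port, for fixed $\lambda\neq0$ and $u$. The two free coordinates determine $(v^1,v^2)$ bijectively.

We now describe the code. Charlie sends $\Theta^n$. Both encoders send the same linear hash of their $\mathbb Z_Q$-coordinates, at rate $H(e)+o(1)$. As in [12], Bob recovers $e^n$ from the difference, and hence all free coordinates of $Z^n$.

Using $\Theta^n$, the encoders arrange the time indices into copies of the structure. With high probability at most $(\kappa+o(1))n$ indices remain, and the symbols there are sent uncoded.

On one copy, write the $V^L\rtimes T^L$-parts as $X=(v,a)$, $Z=(z,s)$ and $Y=(v',b)=(z+sv,\,s+a)$. The encoders send

$$
(a+T_0,\ v+aB)\qquad\text{and}\qquad(b+T_0,\ v'+bB).
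$$

By fact 2, $aB$ depends only on $a+T_0$. By facts 1 and 3, each message therefore takes $2^{L(h-H(e))}$ values.

Bob computes $s+T_0$ and recovers $s$ by fact 1. He then computes $(v'+bB)-s(v+aB)=z+bB$ and recovers $z$ by fact 3.

For the last assertion, Charlie also sends $(J^n,W^n)$, and Bob outputs $S^n$. ∎

## 5. Codes give structures

Call $p$ *$(\varepsilon,\delta)$-feasible* if, for some $n$, there are encoders for $P_{p,\varepsilon}$ with rates at most $h+\delta$ and $R+\delta$ such that $H(S^n\mid M,K)\le n\delta$.

**Lemma 6.** Given $\delta>0$, one can compute $\delta'>0$ with the following property. If $\mathbf r_{p,\varepsilon}$ is at distance less than $\delta'$ from $\mathcal R(P_{p,\varepsilon},d)$, then $p$ is $(\varepsilon,\delta)$-feasible.

*Proof.* Take a code with rates at most $h+\delta'$ and $R+\delta'$, and distortion at most $\delta'$. Since the source is memoryless,

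$$
n(h+\delta')\ge I(Z^n,F^n;\hat A^n\mid C^n)\ge\sum_iI(Z_i,F_i;\hat A_i\mid C_i).
$$

Fix a position and drop its index. Let $D$ be its expected distortion. Let $\alpha$ be the probability of the event $\mathcal E=\{(\hat\jmath,\hat w)\ne(J,W)\}$, which is determined by $(\hat A,C)$.

Outside $\mathcal E$, zero distortion forces $\hat A=S$, because $F_J$ is injective. With $h_2$ denoting binary entropy, it follows that

$$
I(Z;\hat A\mid C)\ge h-h_2(D)-(\alpha+D)\log|G|.
$$

Given $(Z,C)$, any fixed output with $(\hat\jmath,\hat w)\ne(J,W)$ satisfies $F_{\hat\jmath}(\hat z)=\hat w$ with probability at most $1/(N-1)$. Raising this probability to $\beta$ costs relative entropy at least $\beta\log(N-1)-1$. Hence

$$
I(F;\hat A\mid Z,C)\ge(\alpha-D)(\log|G|+2)-\alpha.
$$

The two bounds sum to $h+\alpha-h_2(D)-2D(\log|G|+1)$. For $\delta'\le\frac12$, the average of $\alpha$ over positions is thus at most $\delta'+h_2(\delta')+2\delta'(\log|G|+1)$. Since $\Pr(\hat A\ne S)\le\alpha+D$, Fano's inequality finishes the proof. ∎

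**Proposition 7.** Given $\eta>0$, one can compute rational $\varepsilon\in(0,1)$ and $\delta>0$ such that every $(\varepsilon,\delta)$-feasible $p$ is within $\eta$ of the frequency of a structure with defect at most $\eta$.

The rest of this section proves Proposition 7. Fix encoders witnessing feasibility. By concatenation, we may take $n$ as large as we wish. From now on, $\Theta,X,Z,\dots$ denote blocks of length $n$, while $h$ and $H(e)$ remain single-letter entropies.

We use two standard inequalities for group-valued random variables [20]. If $\gamma$ is independent of the pair $(\alpha,\beta)$, then

$$
H(\alpha\beta)+H(\gamma)\le H(\alpha\gamma^{-1})+H(\gamma\beta).\tag{1}
$$

Indeed, the pair $(\alpha\gamma^{-1},\gamma\beta)$ determines $\alpha\beta$, and has entropy $H(\gamma)$ given $(\alpha,\beta)$.

If $\alpha,\beta,\gamma$ are independent, then

$$
H(\alpha\beta\gamma)+H(\beta)\le H(\alpha\beta)+H(\beta\gamma).\tag{2}
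$$

This is the data processing inequality $I(\alpha;\alpha\beta\gamma)\le I(\alpha;\alpha\beta)$. Neither inequality needs commutativity.

### Step 1. Given $S$, the messages nearly determine each other

We have $H(M)=I(M;C)+I(M;Z\mid C)+H(M\mid Z,C)$, and $I(M;Z\mid C)\ge nh-n\delta$. Thus

$$
H(M)\ge nh-n\delta,\qquad I(M;C)+H(M\mid Z,C)\le2n\delta.
$$

Let $F_J$ denote the sequence of selected tables. Then

$$
H(M\mid\Theta,X,J,F_J)=H(M\mid\Theta,X,J,F_J,Z)\le H(M\mid Z,C)\le2n\delta.
$$

By symmetry, the same bound holds with $F_{1-J}$ in place of $F_J$. These two sequences are independent given $(\Theta,X,J)$, so their conditional mutual informations with $M$ sum to at most $H(M\mid\Theta,X)$. It follows that $H(M\mid\Theta,X)\le4n\delta$.

Since $F$ is independent of $(\Theta,X,Y)$,

$$
I(M;\Theta,F,Y)\le I(M;C)+I(M;F\mid\Theta,X,Y)\le6n\delta.\tag{3}
$$

The independence properties noted in Section 3 now give

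$$
\begin{aligned}
H(M\mid S)&\ge H(M\mid\Theta,F)\ge nh-7n\delta,\\
H(K\mid S)&=H(K\mid\Theta,J,W)\ge I(K;Z\mid\Theta,J,W,X)\\
&\ge nh-H(M\mid\Theta,X)-H(Z\mid M,K)\ge nh-5n\delta,\\
H(M,K\mid S)&=H(M,K)+H(S\mid M,K)-nR\le nh+3n\delta.
\end{aligned}
$$

Therefore

$$
H(M\mid K,S)+H(K\mid M,S)\le18n\delta.\tag{4}
$$

### Step 2. Alice's encoder is nearly translation invariant

Fix a type $t$ and consider single letters. Define a Markov chain on Alice's symbols by drawing $C$ given $A$, and then a new $A$ given $C$. Its stationary law $\mu$ is uniform.

One step can stay put or replace either table arbitrarily. It can also, with a suitable change of table, multiply $X$ on the left by any element of the support of $Z$. The chain is therefore irreducible and aperiodic. For rational $\varepsilon$, we can compute $k_0$ such that, for every $t$, the endpoints of a stationary path of $k_0$ steps have joint law at least $\frac12\mu\otimes\mu$.

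The path law is then an equal mixture of two laws. Both have endpoint marginals $\mu$, and under the first the endpoints are independent. Concatenate one path of each kind, in uniformly random order and conditionally independently given their common endpoint. This gives a path

$$
A_0,C_1,A_1,\dots,C_k,A_k,\qquad k=2k_0.
$$

Every adjacent pair has the source law given $t$, and $A_0$ and $A_k$ are exactly independent.

Multiply all the $X$- and $Y$-components on the right by one independent uniform element of $G_t$. This preserves both properties. Then carry out the construction independently at each position, given $\Theta$.

Let $\Xi$ collect $\Theta$, all the tables, and the values of $S$ for all adjacent pairs. Write $A_0=(\Theta,X,F)$ and $A_k=(\Theta,X',F')$, and let $M$ and $M'$ be their messages. Put

$$
U=XX'^{-1},\qquad\Phi=(\Theta,F,F'),\qquad\Delta_1=18kn\delta.
$$

Summing (4) along the path bounds both $H(M\mid M',\Xi)$ and $H(M'\mid M,\Xi)$ by $\Delta_1$.

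The pair $(\Phi,U)$ is a function of $\Xi$. Because of the right multiplication, $X$ is uniform given $\Xi$. Hence the conditional law of $(M,M')$ given $\Xi$ depends only on $(\Phi,U)$, and

$$
H(M\mid M',\Phi,U)\le\Delta_1,\qquad H(M'\mid M,\Phi,U)\le\Delta_1.\tag{5}
$$

Given $\Phi$, the elements $X$ and $X'$ are independent and uniform in $G_\Theta=\prod_iG_{\Theta_i}$.

### Step 3. An approximate subgroup

For $X\in G_\theta$, define two partial descriptions.

- $X^\sharp$ lists the signals $\tau_{\rho,0}$ and, at every out-port, the triple $(c,u,\sigma)$, where $c=\lambda^{-1}v^1$.
- $X^\flat$ is $X$ with the coordinates $v^2$ at out-ports deleted. The map $X\mapsto X^\flat$ is a quotient homomorphism.

**Lemma 8.** Given a rational $\xi\in(0,1)$, one can compute $\varepsilon$ and $\delta$ such that the following holds for every $(\varepsilon,\delta)$-feasible $p$. There are $n$ with $\Delta:=\xi^2n\ge1$, a sequence $\theta\in\Sigma^n$ with frequency within $\xi^2$ of $p$, and a random $X\in G_\theta$ such that:

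- **(A)** for independent copies $X_1,X_2$ of $X$, both $H(X_1X_2^{-1})$ and $H(X_1^{-1}X_2)$ are at most $H(X)+\Delta$;
- **(B)** $H(X^\sharp)$ is within $\Delta$ of its largest possible value;
- **(C)** $H(X\mid X^\flat)\le\Delta$.

*Proof.* Continue with the variables of Step 2. Put $\Omega_0=(\Phi,M,M')$ and $\Omega=(\Omega_0,U)$, and write $H_0$ for entropy given $\Omega_0$. We will condition on a suitable value of $\Omega$, as in the entropic Balog–Szemerédi–Gowers lemma [20].

Given $\Omega_0$, the elements $X$ and $X'$ are independent. Since $U$ is independent of $(\Phi,X)$, (5) gives

$$
H_0(U)-H_0(X')=I(X;U\mid\Omega_0)\le I(X;U,M'\mid\Phi,M)\le\Delta_1.\tag{6}
$$

Symmetrically, $H_0(U)-H_0(X)\le\Delta_1$. Hence $H(X\mid\Omega)\ge H_0(U)-2\Delta_1$.

*Estimate for (A).* Let $X_1,X_2$ be conditionally independent copies of $X$ given $\Omega$, and put $X_j'=U^{-1}X_j$. Apply (1) given $\Omega_0$, with $\gamma$ a fresh copy of $X'$. This yields

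$$
H_0(X_1X_2^{-1})\le2H_0(U)-H_0(X')\le H_0(U)+\Delta_1.
$$

Next, $X_1^{-1}X_2=X_1'^{-1}X_2'$, and $H_0(X_1,X_2,X_1',X_2')=2H_0(X)+2H_0(X')-H_0(U)$. Thus

$$
H_0(X_1^{-1}X_2)\le I(X_1,X_2;X_1',X_2'\mid\Omega_0)\le H_0(U).
$$

Given $\Omega$, both products therefore have entropy at most $H(X\mid\Omega)+3\Delta_1$.

*Estimate for (B).* In the original source, $v^1(Y)=v^1(Z)+\lambda(Y)\,c(X)$ at each out-port. So $X^\sharp$ is determined by $\Theta$, $Y$ and the sequence $e$. It is also uniform given $\Phi$. By (3) and (6),

$$
I(X^\sharp;\Omega)\le6n\delta+nH(e)+\Delta_1.
$$

*Estimate for (C).* The coordinates $v^2$ of $Z$ at out-ports are uniform and independent of its other coordinates. Hence, in the original source, $Y$ is independent of $(X,F)$ given $(\Theta,X^\flat)$. By (3),

$$
H(X\mid X^\flat,\Omega)\le H(X\mid Y,\Theta,F,M)=nh-H(M\mid\Theta,F,Y)\le7n\delta.
$$

For each value of $\Omega$, add the two entropy excesses in (A), the deficit in (B), the entropy in (C), and $n$ times the distance from the frequency of $\Theta$ to $p$. These five terms are nonnegative, and their expected sum is at most

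$$
(126k+13)n\delta+nH(e)+\sqrt{|\Sigma|n}.
$$

Choose first $\varepsilon$, which fixes $k$, then $\delta$, and then $n$, so that each of these three terms is at most $\xi^2n/3$. Some value of $\Omega$ then has all the required properties. ∎

Fix $\theta$ and $X$ as in Lemma 8. It remains to find permutations which, together with $\theta$, have defect $O(\xi)$. Let $\mathrm{Out}$ and $\mathrm{In}$ be the sets of all out-ports and all in-ports over the $n$ positions. Each has size $n|\Gamma|$.

### Step 4. A length function

For a random element $\alpha\in G_\theta$, define

$$
\|\alpha\|=H(X_1\alpha X_2^{-1})-H(X)\ge0,
$$

where $X_1,X_2$ are fresh independent copies of $X$. Let $\omega$ have the law of $X_1^{-1}X_2$.

**Lemma 9.**

- (a) $\|\alpha^{-1}\|=\|\alpha\|$ and $\|\alpha\beta\|\le\|\alpha\|+\|\beta\|$, even when $\alpha$ and $\beta$ are dependent.
- (b) $\|\omega\|\le3\Delta$.
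- (c) $H(\alpha\mid\alpha^\flat)\le\|\alpha\|+\Delta$.
- (d) Every assignment of the out-port signs and the signals $\tau_{\rho,0}$ extends to a deterministic $y\in G_\theta$ with $\|y\|=O(\xi n)$.

*Proof.* (a) Inversion preserves entropy. For the triangle inequality, apply (1) to $X_1\alpha$, $\beta X_2^{-1}$ and a third copy of $X$.

(b) Apply (2) twice to the product $X_1X_3^{-1}X_4X_2^{-1}$ of independent copies, and use (A).

(c) By (C),

$$
H(X)+\|\alpha\|\ge H(X_1\alpha)\ge H(X_1^\flat\alpha^\flat)+H(X_1\alpha\mid X_1,\alpha^\flat)\ge H(X)-\Delta+H(\alpha\mid\alpha^\flat).
$$

(d) Let $\mathrm{pr}$ be the homomorphism that reads the prescribed coordinates. By (B), $H(\mathrm{pr}\,\omega)$ is within $\Delta$ of its maximum.

Conditioning reduces entropy, so the mean of $\|y\|$ over the values $y$ of $\omega$ is at most $3\Delta$. Thus $\omega$ lies in $\mathcal Y=\{y:\|y\|\le6\Delta\}$ with probability at least $\frac12$. Splitting $H(\mathrm{pr}\,\omega)$ according to this event shows that $\mathrm{pr}\,\mathcal Y$ has density at least $2^{-2\Delta-2}$.

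By the bounded differences inequality [21], two subsets of an $n$-fold product with this density contain points at Hamming distance $O(\sqrt{n\Delta})=O(\xi n)$. Apply this to $\mathrm{pr}\,\mathcal Y$ and its translate by the prescribed assignment. We obtain $y_1,y_2\in\mathcal Y$ such that $y_1y_2^{-1}$ has the prescribed coordinates outside $O(\xi n)$ positions.

Correct these positions by multiplying by an element supported on them. An element supported on $j$ positions has length at most $\Delta+j\log|G|$, so (a) finishes the proof. ∎

Call a deterministic element *short* if it satisfies the length bound in (d).

### Step 5. Out-ports and in-ports have the same statistics

Let $V_2\le G_\theta$ be the subgroup in which only the coordinates $v^2$ may be nonzero. Conjugation by $y$ multiplies the coordinate of $V_2$ at a port $x$ by the multiplier $\lambda_x(y)$.

**Lemma 10.** There is a random $\gamma\in V_2$ with $\|\gamma\|=O(\xi n)$ whose out-port coordinates have joint entropy at least $|\mathrm{Out}|\log q-O(\xi n)$.

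*Proof.* Take independent copies $\omega_1,\omega_2,\omega_3$ of $\omega$, and put

$$
\chi=[\omega_3^m,[\omega_1,\omega_2]],\qquad\text{where }[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}.
$$

The inner commutator lies in $V^n$, and all multipliers of $\omega_3^m$ equal $1$. Hence $\chi\in V_2$, and its coordinate at a port is $m\,u(\omega_3)\,v^1([\omega_1,\omega_2])$. By Lemma 9, $\|\chi\|=O(\Delta)$.

Call an out-port *typical* if, under $X$, each of the $2q^2$ values of $(c,u,\sigma)$ at that port has probability at least $1/(4q^2)$. By (B), subadditivity of entropy and Pinsker's inequality, only $O(\Delta)$ out-ports are atypical.

We claim that $\chi$ is nonzero at a typical port with probability at least $(4q^2)^{-6}$. To see this, map a group element to the affine map $z\mapsto\lambda z+v^1$ of $\mathbb F_q$ given by that port. This is a homomorphism, and the image of $X$ sends $-c$ to $0$.

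If two samples of $X$ have equal $c$ and different signs, the image of $X_1^{-1}X_2$ therefore has $-c$ as its unique fixed point. Arrange this with $c=0$ for $\omega_1$ and with $c=1$ for $\omega_2$. Their images then do not commute, so $v^1([\omega_1,\omega_2])\ne0$. Finally, give the two samples defining $\omega_3$ different shears. Since $m\ne0$ in $\mathbb F_q$, the claim follows.

We now amplify using random signs. Let $n_0=\lceil1/\xi\rceil$. Take independent copies $\chi_j$ of $\chi$ and $\omega_j'$ of $\omega$, and set

$$
\gamma=\prod_{j=1}^{n_0}(\omega'_j)^{m/2}\,\chi_j\,(\omega'_j)^{-m/2}.
$$

Then $\|\gamma\|=O(n_0\Delta)=O(\xi n)$. Since $m/2=\prod_\rho m_\rho$ is odd, the coordinate of $\gamma$ at $x$ is $\sum_j(-1)^{\sigma_x(\omega'_j)}\chi_{j,x}$.

Condition on the $\chi_j$, and let $k_x$ count those that are nonzero at $x$. Put $\vartheta=\cos(\pi/q)<1$. By Fourier inversion on $\mathbb F_q$, at most a fraction $q^{-1}+\vartheta^{k_x}$ of the sign choices at $x$ produce any given sum.

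By (B), the array of all $n_0|\mathrm{Out}|$ out-port signs has entropy at least $n_0(|\mathrm{Out}|-\Delta)$. Subtracting the logarithm of the largest fibre of the map from signs to sums gives

$$
H(\gamma_{\mathrm{Out}})\ge|\mathrm{Out}|\log q-n_0\Delta-\sum_{x\in\mathrm{Out}}\mathbb E\log(1+q\vartheta^{k_x}).
$$

At a typical port, the claim makes $\mathbb E\vartheta^{k_x}$ exponentially small in $n_0$, and hence $O(\xi)$. The atypical ports contribute $O(\Delta)$ in total. ∎

**Lemma 11.** Let $y_1,y_2,y_3$ be short, and let $\lambda_1,\lambda_2,\lambda_3\in\mathbb F_q^\times$. Let $\mathcal X$ be the set of ports $x$ with $\lambda_x(y_j)=\lambda_j$ for all $j$. Then

$$
\bigl|\,|\mathcal X\cap\mathrm{Out}|-|\mathcal X\cap\mathrm{In}|\,\bigr|=O(\xi n).
$$

*Proof.* Regard each $y_j$ as a linear operator on $V_2$, acting by conjugation. The projection onto the coordinates in $\mathcal X$ is

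$$
\prod_{j=1}^3\bigl(1-(y_j-\lambda_j)^{q-1}\bigr).
$$

Expanding this polynomial writes the projection $\gamma'$ of $\gamma$ as a word of bounded length in $\gamma$ and the $y_j^{\pm1}$. So $\|\gamma'\|=O(\xi n)$. Lemmas 10 and 9(c) give

$$
|\mathcal X\cap\mathrm{Out}|\log q-O(\xi n)\le H(\gamma')\le|\mathcal X\cap\mathrm{In}|\log q+O(\xi n).
$$

For the reverse inequality, sum over all other triples $(\lambda_1,\lambda_2,\lambda_3)$ and use $|\mathrm{Out}|=|\mathrm{In}|$. ∎

### Step 6. Recovering the permutations

The next argument is a robust version of the familiar fact that a weight-preserving linear bijection of $\mathbb F_2^k$ permutes the coordinates.

For $s\in\mathbb F_2^{\mathrm{Out}}$, choose a short $y_s$ with out-port signs $s$. Let $\Psi(s)\in\mathbb F_2^{\mathrm{In}}$ be its vector of in-port signs. Write $|\cdot|$ for Hamming weight. Multipliers determine signs, so Lemma 11 gives, for all $s$ and $s'$,

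$$
|\Psi(s)|=|s|+O(\xi n),\qquad|\Psi(s)+\Psi(s')+\Psi(s+s')|=O(\xi n).\tag{7}
$$

We use the linearity test [22]. It states that every $f:\mathbb F_2^k\to\mathbb F_2$ differs from some linear form on a fraction of inputs at most $\Pr[f(s)+f(s')\ne f(s+s')]$, where $s,s'$ are independent and uniform.

Applied to each coordinate of $\Psi$, it gives a matrix $\Lambda$ with $\mathbb E_s|\Psi(s)+\Lambda s|=O(\xi n)$. Averaging the second estimate in (7) over $s'$ then yields, for every $s$,

$$
|\Psi(s)+\Lambda s|=O(\xi n),\qquad|\Lambda s|=|s|+O(\xi n).\tag{8}
$$

Apply the second estimate in (8) in three ways.

1. Average it over uniform $s$. This shows that $\Lambda$ has $O(\xi n)$ zero rows.
2. Average it over $s$ with independent Bernoulli$(1/4)$ entries. A row of weight one contributes $1/4$, and a heavier row contributes at least $3/8$. So there are only $O(\xi n)$ heavier rows.
3. Let $s$ be the indicator of the columns used by no row of weight one. This shows that there are only $O(\xi n)$ such columns.

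Choose a row of weight one for each of the other columns, and extend this choice to a bijection $\Pi:\mathrm{Out}\to\mathrm{In}$. For each $s$, we then have $\Psi(s)_{\Pi x}=s_x$ for all but $O(\xi n)$ ports $x$.

Now let $y$ be short and $\lambda\in\mathbb F_q^\times$. Let $s$ indicate the out-ports where $y$ has multiplier $\lambda$. By Lemma 11 applied to $y$ and $y_s$, only $O(\xi n)$ in-ports lie in the support of $\Psi(s)$ and have a $y$-multiplier other than $\lambda$. Summing over $\lambda$, we conclude that every short $y$ satisfies

$$
\lambda_{\Pi x}(y)=\lambda_x(y)\quad\text{for all but }O(\xi n)\text{ ports }x\in\mathrm{Out}.\tag{9}
$$

Take a short $y$ with every $\tau_{\rho,0}$ equal to $1$, and consider the trivial rule $\rho=(g,\Sigma,\Sigma)$. The exponent of $\zeta_\rho$ is $1$ at the out-ports of $g$, and $0$ at the in-ports of every other generator. By (9), $\Pi$ preserves the generator at all but $O(\xi n)$ ports.

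After changing $O(\xi n)$ values, which preserves (9), we may therefore assume that

$$
\Pi(i,g,\mathrm{out})=(\pi_gi,g,\mathrm{in})
$$

for permutations $\pi_g$ of $[n]$.

Finally, let $\rho$ be any rule, with word $w$. Compare the exponents of $\zeta_\rho$ in (9) along the letters of $w$. For every short $y$, this gives

$$
\bar\tau_{\rho,\ell}(wi)=\bar\tau_{\rho,0}(i)\quad\text{for all but }O(\xi n)\text{ points }i.\tag{10}
$$

For a transport rule, take all $\tau_{\rho,0}(i)=1$. Every violation of the rule is then an exception in (10).

For a loop rule, choose the $\tau_{\rho,0}(i)$ independently and uniformly. If $\theta_i\in E$ and $wi\ne i$, then $i$ is an exception with probability at least $\frac12$.

Each rule therefore fails at only $O(\xi n)$ points. Choosing $\xi$ small enough proves Proposition 7. ∎

## 6. Proof of Theorem 1

We use the following result of Bowen, Chapman, Lubotzky and Vidick, proved in the two papers [18] by strengthening $\mathrm{MIP}^*=\mathrm{RE}$ [23]. Their "sofic value of a subgroup test" is a supremum of the form below.

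> **Theorem [18].** For a finitely generated free group $\mathcal F$, a finite set $\mathcal K\subset\mathcal F$ and a function $\varphi:2^{\mathcal K}\to[0,1]\cap\mathbb Q$, put
> $$\mathrm{val}=\sup\ \mathbb E_i\,\varphi(\{w\in\mathcal K:wi=i\}).$$
> The supremum is over actions of $\mathcal F$ on finite sets, and $i$ is a uniform point. No algorithm, given these data and a rational $\eta>0$, computes $\mathrm{val}$ to within $\eta$.

Suppose distances to $\mathcal R(P,d)$ could be approximated. We show how to approximate $\mathrm{val}$. We may assume $1\notin\mathcal K$. Build the rule system of Lemma 4 with a single label, and let $\varphi(p)$ be the mean of $\varphi$ under $\nu(p)$.

By Lemma 4(b), Proposition 7 and Lemma 6, we can compute $\varepsilon$ and $\delta'$ such that

$$
\operatorname{dist}\bigl(\mathbf r_{p,\varepsilon},\mathcal R(P_{p,\varepsilon},d)\bigr)<\delta'
\quad\Longrightarrow\quad\varphi(p)\le\mathrm{val}+\eta.\tag{11}
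$$

Choose a positive rational $\kappa\le\eta$ with $\kappa\log|G|\le\delta'/4$. Consider the finitely many laws $p$ with denominator $\lceil|\Sigma|/\kappa\rceil$. For each, estimate the distance in (11) to within $\delta'/4$, using a rational approximation of the target. Keep $p$ if the estimate is at most $\delta'/2$. By (11), every retained $p$ has $\varphi(p)\le\mathrm{val}+\eta$.

Conversely, each finite action gives a perfect structure, with some frequency $p^*$. Rounding $(1-\kappa)p^*$ upward and distributing the remaining mass gives a grid point $p\ge(1-\kappa)p^*$. By Proposition 5 this $p$ is retained, and $\varphi(p)\ge\varphi(p^*)-\eta$.

The largest retained value of $\varphi(p)$ is thus within $\eta$ of $\mathrm{val}$, a contradiction.

### Strictly positive sources

Form $P^\beta$ from $P_{p,\varepsilon}$ by replacing each of $A$ and $C$, independently with probability $\beta$, by a uniform symbol. This source is strictly positive.

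Encoders for $P_{p,\varepsilon}$ can simulate the replacements and then fix their random choices. So a code for $P^\beta$ gives one for $P_{p,\varepsilon}$ with the same rates and distortion larger by at most $\beta$. For $\beta\le\delta'/2$, implication (11) therefore holds for $P^\beta$ with $\delta'/2$ in place of $\delta'$.

To run the same algorithm, it remains to show the following. If $p\ge(1-\kappa)p^*$, the target can be brought arbitrarily close to $\mathcal R(P^\beta,d)$ by taking $\kappa$ and $\beta$ computably small, *independently of the size $L$ of the perfect structure*.

Take $k$ disjoint copies of the structure, and call their $kL$ points *slots*. Split the slots into $L$ batches of size $k$ whose frequencies are, on average, within $\sqrt{|\Sigma|/k}$ of $p^*$. A random split achieves this in expectation. Split each block of $kL$ time indices into corresponding batches.

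Within a batch, each encoder assigns indices bijectively to slots, by a fixed rule that maximizes the number of agreements between its observed types and the slot types. The encoders then send the cosets of Proposition 5, computed using the slot types.

Charlie also sends his observed $(\Theta,J,W)$, so Bob knows Charlie's assignment. Linear hashes convey the differences of the observed $\mathbb Z_Q$-coordinates. By continuity of entropy, the rates tend to $(h,R)$ as $\beta\to0$, at a computable speed independent of $L$ and $p$.

Call a slot *good* if it receives an index of its own type and no symbol in its batch was replaced. The expected fraction of bad slots is $O(k\beta+\kappa+k^{-1/2})$. At good slots, Bob has the correct free coordinates of $YX^{-1}$. He decodes as in Proposition 5.

Decoding errors spread only locally. Let $\ell^*$ be the length of the longest rule, and measure distance in the graph generated by the $\pi_g$. Bob's error $\hat s-s$ lies in $T_0$, so it vanishes at slots farther than $\ell^*$ from every bad slot. Since $\hat s\,aB=bB$ still holds, his estimate satisfies $\hat z-(v'-\hat sv)\in bB$. By fact 3, $\hat z=z$ at slots farther than $\ell^*+1$ from every bad slot.

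The graph has bounded degree, so the distortion is $O(k\beta+\kappa+k^{-1/2})$. Choose $k$ large, and then $\kappa$ and $\beta$ small. ∎

## 7. Proof of Theorem 2

Wilkie's theorem [19] implies that every definable subset of $\mathbb R$ is a finite union of points and intervals. We will define the positive integers from the rate–distortion region.

Let $\mathcal F$ be free on $a,b$, and take $\mathcal K=\{a,b,a^{-1}b^{-1}ab\}$. Use four labels to specify nested sets $\mathsf O\subseteq\mathsf B\subseteq\mathsf T$. These will be the corners, bases and areas of triangles. Call a point $i$ *legal* if:

1. $abi=bai$;
2. $i\in\mathsf B\setminus\mathsf O$ implies $ai\in\mathsf B$;
3. $i\in\mathsf T$ and $ai\in\mathsf T$ together imply $bi\in\mathsf T\setminus\mathsf B$.

Legality depends only on the view. Write $\mathsf o,\mathsf b,\mathsf t$ for the densities of the three sets, and $\eta$ for the density of illegal points.

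**An inequality.** For each integer $k\ge1$, every finite labelled action satisfies

$$
\mathsf t\ge k\,\mathsf b-\binom k2\mathsf o-O_k(\eta).\tag{12}
$$

To prove this, let $\mathsf B_r=\{i:i,ai,\dots,a^ri\in\mathsf B\}$. By condition 2, its density is at least $\mathsf b-r\mathsf o-r\eta$.

For $r\ge1$, we claim that $b^ri\in\mathsf T\setminus\mathsf B$ for all $i\in\mathsf B_r$ outside a set of density $O_r(\eta)$. Indeed, both $i$ and $ai$ lie in $\mathsf B_{r-1}$. By induction and condition 1, outside such a set both $b^{r-1}i$ and $ab^{r-1}i=b^{r-1}ai$ lie in $\mathsf T$. Condition 3 gives the claim.

Thus, apart from these exceptions, each point of $b^r\mathsf B_r$ lies in $\mathsf T$ and first reaches $\mathsf B$ after exactly $r$ applications of $b^{-1}$. Such points are distinct for different $r$. Summing over $0\le r<k$ proves (12). By continuity, (12) also holds on the closure of $\mathrm{Stat}$.

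**Examples.** For an integer $L\ge1$, act on $\mathbb Z_{L+1}^2$ by $a(x,y)=(x-1,y)$ and $b(x,y)=(x,y+1)$. Take

$$
\mathsf T=\{0\le y\le x<L\},\qquad\mathsf B=\mathsf T\cap\{y=0\},\qquad\mathsf O=\{(0,0)\}.
$$

Every point is legal, so

$$
\eta=0,\qquad\mathsf o>0,\qquad\mathsf b=L\,\mathsf o,\qquad\mathsf t=\tfrac12L(L+1)\,\mathsf o.\tag{13}
$$

Conversely, suppose a point in the closure of $\mathrm{Stat}$ satisfies (13) for a real $L>0$. Then (12) becomes $(L-k)(L-k+1)\ge0$ for every integer $k\ge1$. This forces $L$ to be an integer.

**Conclusion.** Apply Lemma 4 and Section 3 to these views. This fixes the alphabets and $d$. Put

$$
\mathcal P=\{p:\ \mathbf r_{p,\varepsilon}\in\mathcal R(P_{p,\varepsilon},d)\text{ for all }\varepsilon\in(0,1)\}.
$$

By Proposition 5, Lemma 6, Proposition 7 and Lemma 4,

$$
\mathrm{Stat}\subseteq\nu(\mathcal P)\subseteq\overline{\mathrm{Stat}}.
$$

The maps $(p,\varepsilon)\mapsto P_{p,\varepsilon}$ and $(p,\varepsilon)\mapsto\mathbf r_{p,\varepsilon}$ are definable. If the region were definable, then $\mathcal P$ would be too. So would the set of real $L>0$ for which some point of $\nu(\mathcal P)$ satisfies (13). That set is $\{1,2,3,\dots\}$, contradicting Wilkie's theorem. ∎

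## 8. Proof of Corollary 3

For (a), give Charlie's source the zero distortion measure.

For (b), the constraint that the equivocation be at least zero is vacuous. That slice of the region is therefore $\mathcal R(P,d)$, whatever the eavesdropper observes. The model of [3] takes $\hat{\mathcal A}=\mathcal A$. Our reproduction alphabet is smaller than $\mathcal A$, so we can repeat letters.

For (c) and (d), note that the uncomputability and non-definability arguments use only two properties of the target point:

- it is within $\kappa\log|G|$ of the region whenever $p\ge(1-\kappa)p^*$ for a perfect frequency $p^*$;
- if it is within a computably small distance of the region, then $p$ is $(\varepsilon,\delta)$-feasible.

For (c), let the encoders observe $(\Theta,X)$ and $(\Theta,Y)$, and let the function be $(\Theta,YX^{-1})$. The target is $(h,H(p)+h)$. The first property is Proposition 5. The second follows from Fano's inequality, after appending $(J^n,W^n)$ to the second message.

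For (d), we adapt the modulo-sum relay channel of [24]. Identify $\Sigma\times G$ with a cyclic group. The receiver observes the sender's input plus $(\Theta,Z)$, and the relays observe $(\Theta,X)$ and $(\Theta,Y)$. With fixed $n$-letter relay encoders producing $M$ and $K$, the largest mutual information per letter between sender and receiver is

$$
\log(|\Sigma||G|)-\tfrac1nH(\Theta^n,Z^n\mid M,K).
$$

Take as target the link rates $(h,H(p)+h)$ and the message rate $\log(|\Sigma||G|)$. The first property follows from Proposition 5 and the channel coding theorem. The second follows from Fano's inequality, as in (c). ∎

## References

"IT" abbreviates *IEEE Transactions on Information Theory*.

1. T. Berger, K. Housewright, J. Omura, S. Tung, J. Wolfowitz, An upper bound on the rate distortion function for source coding with partial side information at the decoder, IT 25 (1979).
2. T. Berger, Multiterminal source coding, in *The Information Theory Approach to Communications*, Springer, 1978. S.-Y. Tung, *Multiterminal Source Coding*, PhD thesis, Cornell, 1978.
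3. J. Villard, P. Piantanida, Secure multiterminal source coding with side information at the eavesdropper, IT 59 (2013).
4. D. Slepian, J. Wolf, IT 19 (1973). A. Wyner, IT 21 (1975). R. Ahlswede, J. Körner, IT 21 (1975). T. Berger, R. Yeung, IT 35 (1989).
5. A. Wyner, J. Ziv, The rate-distortion function for source coding with side information at the decoder, IT 22 (1976).
6. Y. Oohama, Gaussian multiterminal source coding, IT 43 (1997). A. Wagner, S. Tavildar, P. Viswanath, Rate region of the quadratic Gaussian two-encoder source-coding problem, IT 54 (2008).
7. T. Courtade, T. Weissman, Multiterminal source coding under logarithmic loss, IT 60 (2014).
8. *Rate Region of Two-Terminal Source Coding at Low Distortions*, arXiv:2612.09050.
9. A. Wagner, B. Kelly, Y. Altuğ, Distributed rate-distortion with common components, IT 57 (2011).
10. F. Shirani, S. S. Pradhan, A new achievable rate-distortion region for distributed source coding, arXiv:1906.08810.
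11. A. Wagner, V. Anantharam, An improved outer bound for multiterminal source coding, IT 54 (2008).
12. J. Körner, K. Marton, How to encode the modulo-two sum of binary sources, IT 25 (1979).
13. Y. Tsujino, S. Watanabe, The condition for structured coding to improve random coding in the binary modulo-sum problem, arXiv:2606.25570.
14. J. Körner, The concept of single-letterization in information theory, in *Open Problems in Communication and Computation*, Springer, 1987.
15. D. Elkouss, D. Pérez-García, Memory effects can make the transmission capability of a communication channel uncomputable, *Nature Communications* 9 (2018). M. Agarwal, arXiv:1804.05977.
16. C. T. Li, Undecidability of network coding, conditional information inequalities, and conditional independence implication, arXiv:2205.11461. G. Yashfe, On the recognition problem for limits of entropy functions, arXiv:2509.06302, building on joint work with L. Kühne.
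17. C. T. Li, First-order theory of probabilistic independence and single-letter characterizations of capacity regions, arXiv:2108.07324.
18. L. Bowen, M. Chapman, A. Lubotzky, T. Vidick, The Aldous–Lyons conjecture I: Subgroup tests, arXiv:2408.00110. L. Bowen, M. Chapman, T. Vidick, The Aldous–Lyons conjecture II: Undecidability, arXiv:2501.00173.
19. A. Wilkie, Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function, *J. Amer. Math. Soc.* 9 (1996).
20. V. Kaimanovich, A. Vershik, Random walks on discrete groups: boundary and entropy, *Ann. Probab.* 11 (1983). I. Ruzsa, Sumsets and entropy, *Random Structures Algorithms* 34 (2009). T. Tao, Sumset and inverse sumset theory for Shannon entropy, *Combin. Probab. Comput.* 19 (2010).
21. C. McDiarmid, On the method of bounded differences, in *Surveys in Combinatorics*, 1989.
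22. M. Blum, M. Luby, R. Rubinfeld, Self-testing/correcting with applications to numerical problems, *J. Comput. System Sci.* 47 (1993). M. Bellare, D. Coppersmith, J. Håstad, M. Kiwi, M. Sudan, Linearity testing in characteristic two, IT 42 (1996).
23. Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, MIP\* = RE, arXiv:2001.04383.
24. M. Aleksic, P. Razaghi, W. Yu, Capacity of a class of modulo-sum relay channels, IT 55 (2009).
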